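# At a quadratic cylindrical point, the singular set of a minimal hypersurface is a point or an analytic arc

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C$ be an area-minimizing quadratic cone. We show that if a minimal hypersurface in a real-analytic metric has $C\times\mathbb R$ as its unique, multiplicity-one tangent cone at a point, then near that point its singular set is either the point alone or a real-analytic arc. This proves, for quadratic cones, a conjecture of Székelyhidi, who had treated $O(p+1)\times O(q+1)$-invariant hypersurfaces in Euclidean space with $p+q>6$.

## 1. Introduction

Let $p,q\ge1$, $m=p+q$, $n=m+2$, and
$$C=\{(x',x'')\in\mathbb R^{p+1}\times\mathbb R^{q+1}: q|x'|^2=p|x''|^2\}.$$
We assume that $C$ is area minimizing, that is, $m\ge7$, or $m=6$ and $p,q\ge2$. Put $\mathbf C=C\times\mathbb R$, with coordinates $(x,y)$ and $r=|x|$. Let $\gamma<\gamma'$ be the roots of $X^2-(m-1)X+m$.

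These cones are strictly stable and strictly minimizing (see [HS], [ESp]). So $\mathbb R^n$ is foliated by the Hardt–Simon minimal hypersurfaces $H(\lambda)$, $\lambda\in\mathbb R$, with $H(0)=C$ and $\rho H(\lambda)=H(\rho^{1+\gamma}\lambda)$. For $\lambda\neq0$ the leaf is smooth and connected, and near infinity it is the graph over $C$ of $\lambda r^{-\gamma}(1+o(1))$.

### Previous results

Székelyhidi [Sz21] constructed minimal hypersurfaces with tangent cone $\mathbf C$ and an isolated singularity. Near the axis their slices are modeled on $H(y^d)$, for any integer $d>1+\gamma$. He also proved a strong unique continuation theorem and used it to obtain a classification: in Euclidean space, if $m>6$, an $O(p+1)\times O(q+1)$-invariant minimal hypersurface with tangent cone $\mathbf C$ either equals $\mathbf C$ or is a graph over one of his examples. Without symmetry, he proposed as the "most optimistic conjecture" that either the singularity is isolated or the singular set is a real-analytic curve.

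Without symmetry, the following was known.

- Singular sets of minimizing hypersurfaces are rectifiable [Si93], [NV].
- For area-minimizing hypersurfaces in Euclidean space, a multiplicity-one tangent cone $\mathbf C$ is unique. This is due to Simon [Si94] for $m\geq7$, and to Székelyhidi [Sz20] and Firester–Tsiamis–Wang [FTW] for $m=6$.
- The dichotomy fails for smooth metrics. The singular set can be any closed subset of the axis [Si23], even for minimizers [Liu]. Isolated conical singularities can accumulate at a cylindrical point [HaSp].
- Mazzeo–Parker [MP] construct examples of higher codimension whose singular sets are analytic curves. They list the regularity of singular sets in Euclidean or analytic metrics as open. They also mention forthcoming work of Halavati–Spolaor on whether singular sets that are already sufficiently smooth submanifolds must be analytic.

### The new result

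We assume neither symmetry nor any structure of the singular set.

**Theorem 1.** *Let $g$ be a real-analytic metric near $0\in\mathbb R^n\times\mathbb R$, with $g(0)$ Euclidean. Let $M$ be a $g$-stationary integral $n$-varifold such that $\rho^{-1}M\to\mathbf C$ with multiplicity one as $\rho\to0$. Then in a neighborhood of $0$ exactly one of the following holds.*

**(A)** *$\operatorname{sing}M=\{(\xi_*(y),y)\}$ for a real-analytic function $\xi_*$. At each point of this arc the tangent cone is unique, has multiplicity one, and is isometric to $\mathbf C$.*

**(B)** *$\operatorname{sing}M=\{0\}$. There are an integer $d\ge1+\gamma$, points $x(y)=o(|y|)$, and a nonvanishing function $c(t)$ of constant sign such that, with $\lambda(y)=c(|y|)y^d$,*
$$|\lambda(y)|^{-1/(1+\gamma)}\big(M-(x(y),y)\big)\longrightarrow H(\operatorname{sign}\lambda(y))\times\mathbb R$$
*smoothly as $y\to0$ from either side. If $d>1+\gamma$, then $c$ can be taken constant. Otherwise $m=6$, $d=3$, $c(t)\to0$ and $|c(t)|=t^{o(1)}$.*

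The uniqueness theorems quoted above give the following consequence.

**Corollary 2.** *If an area-minimizing hypersurface in Euclidean space has $\mathbf C$ as a multiplicity-one tangent cone at a point, then near that point its singular set is the point alone or a real-analytic arc.*

Both alternatives occur, and every $d>1+\gamma$ occurs by [Sz21]. By [Si23], analyticity of $g$ cannot be weakened to smoothness. We do not treat non-quadratic cones, and we do not decide whether the case $d=1+\gamma$ occurs.

### Method

We approximate $M$, down to radius $\sigma_j\sim2^{-j}$, by solutions that are holomorphic in $y$ on a nearly circular domain of radius $t_j$. Each approximation has a holomorphic *neck function* $F_j$, its coefficient of $r^{-\gamma}$. The construction continues wherever $F_j$ is small. If $t_j\not\to0$ we obtain (A). If $t_j\to0$, a three-circles argument shows that $F_j$ is asymptotically a monomial, which gives (B).

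The use of approximate convexity with a power-saving error, in place of a frequency function, comes from [Sz21]. Deforming a Green's integral into the complex domain is a classical way to prove analyticity [Mo].

## 2. Parametrizing $M$

### Notation

Put $\beta=(m-1)/2$. Then
$$1<\gamma\le2,\qquad \gamma+\tfrac12\le\beta<\gamma'.$$
Let $\Sigma$ be the link of $C$ and $\nu$ its unit normal. The Jacobi operators of $C$ and $\mathbf C$ are
$$L_C=\partial_r^2+\tfrac mr\partial_r+r^{-2}(\Delta_\Sigma+m),\qquad L=\partial_y^2+L_C .$$
The first three eigenvalues of $-\Delta_\Sigma$ are $0,m,2m$. Denote the eigenspaces by $\mathcal E_i$ and the projections by $\Pi_i$, for $i=0,1,2$.

Fix $\mu\in(0,1)$ so small that the only homogeneous Jacobi fields on $C$ with degree in $(-\gamma',1+\mu]$ are the multiples of $r^{-\gamma}$, the translations $\mathcal E_1=\{\xi\cdot\nu\}$, and the rotations $r\mathcal E_2$. Fix an integer $k>n$, and put
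$$\kappa=2^{1+\gamma},\qquad c_0=\frac{\mu}{4\gamma+6+4\mu}.$$
Then fix $\alpha>1$ and $\vartheta>0$ with
$$\kappa^{\alpha^2-1}<2^{c_0/2},\qquad \frac1{1+\alpha}+3\vartheta<\frac12.\tag{2.1}$$

Constants implicit in $\lesssim$ depend only on $p,q,g$. Further small parameters will be chosen in the order $\delta,r_0,\eta,\epsilon_*,t_0$. Let $\chi_\sigma(r)=\chi(r/\sigma)$, where $\chi$ is smooth, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$.

We also write $M$ for its support. A *blow-up* is a limit of $\rho_i^{-1}(M-Z_i)$ with $\rho_i\to0$ and $Z_i\to0$. By monotonicity and Allard's compactness theorem [Al], a blow-up is a Euclidean stationary integral varifold whose density ratios are all at most the density of $\mathbf C$ at $0$.

### A gauge with moving center

For a function $W$ on part of $\mathbf C$, write $W=\xi\cdot\nu+u$, where $\xi=\xi(r,y)\in\mathbb R^n$ and $\Pi_1u=0$. Define
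$$X_W(x,y)=(x+\xi+u\nu,\ y),\qquad DW=(\nabla\xi,\nabla u,u/r).$$
The differential of $X_W$ depends only on $x/r$ and $DW$, and the linearization of its Euclidean mean curvature is $L$. Hence, with the appropriate sign convention, its $g$-mean curvature is $LW-Q(W)$, where
$$Q(W)=A(\mathbf x,DW)\nabla DW+r^{-1}B(\mathbf x,DW),\qquad \mathbf x=(\xi,y,r).\tag{2.2}$$
The coefficients depend smoothly on $x/r$, are holomorphic in the displayed arguments near $0$, and satisfy
$$|A|\lesssim|\mathbf x|+|DW|,\qquad |B|\lesssim|\mathbf x|+|DW|^2.$$
The Christoffel symbols of $g$ enter $B$ with a factor $r$.

**Lemma 3.** *There is $c>0$ with the following property. Suppose that $M_i=\rho_i^{-1}(M-Z_i)$ converges to the blow-up $\mathbf C$. Then on any compact subset of $\{r>0\}$, for large $i$, $M_i$ is parametrized by $X_{W_i}$, with $W_i$ real-analytic and $W_i\to0$ smoothly. For each $(r,y)$, $W_i$ is the only function on $\Sigma$ with $|W_i|\le cr$ whose image lies in $M_i$. Moreover $W_i$ extends holomorphically to complex $|y|<cr$ and tends to zero there.*

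*Proof.* By Allard's theorem, for $|\xi|\ll r$ the translate $M_i-(\xi,0)$ is, near radius $r$, the normal graph of a function $u_i^\xi$. By the interior analytic estimates for analytic elliptic equations [Mo], these functions extend to fixed complex neighborhoods and converge there. The limit is $-\xi\cdot\nu+O(|\xi|^2/r)$. Apply the holomorphic implicit function theorem to the equation $\Pi_1u_i^\xi(r,\cdot,y)=0$ for $\xi$. ∎

Applying this to $\rho^{-1}M$ gives a single function $W$ near the origin. The function $W/r$ and its scale-invariant derivatives tend to zero at the origin in every real region $r\ge\epsilon|y|$, and in the complex region $|y|<cr$. Choose $r_0\le\delta^2$ so that these quantities, up to order $k+2$, are at most $\delta^3$ for $r<2r_0$, both in the complex region and in the real region $r>|y|/2$.

Consider the $1$-Lipschitz functions $0\le s'\le|y|$ on $(-r_0,r_0)$ for which $W$ continues real-analytically to $\{s'(y)<r<2r_0\}$, with image in $M$ and
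$$\sum_{i\le k+1}r^i|\nabla^iDW|\le\delta^2.\tag{2.3}$$
The continuations agree along radial lines. So the infimum $s$ of these functions is again such a function, and $LW=Q(W)$ for $r>s(y)$. Competitors of the form $\max(\epsilon|y|,|y|-y_\epsilon)$, with $y_\epsilon>0$ small, show that $s(y)=o(|y|)$.

We will use the following observation.

$(*)$ *If $s\le\sigma$ on $[y_0-2\sigma,y_0+2\sigma]$, and over this interval $W$ continues as above to $r>\sigma'$, then $s(y_0)\le\sigma'$.*

Indeed, $s(y)\le|y-y_0|$ for $|y-y_0|\ge\sigma$. Therefore $\min(s,\sigma'+|y-y_0|)$ is a competitor.

Next we fill in $W$ down to the axis. Take a Whitney regularization $\tilde s$ of $s$, with $2s\le\tilde s\lesssim s$ and $|\tilde s^{(i)}|\lesssim s^{1-i}$. Put $\xi^0(y)=\xi(\tilde s(y),y)$ and
$$\hat W=\xi^0\cdot\nu+\chi_{\tilde s}\,(W-\xi^0\cdot\nu),$$
with $\hat W=W$ where $s=0$. For small $|y|$, this is smooth on $0<r<2r_0$ and satisfies (2.3) up to a constant factor. It equals $W$ for $r>K_1s(y)$, where $K_1\ge1$ is an absolute constant.

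**Lemma 4.** *If $\delta$ is small, there is $K_0$ with the following property. Let $(x,y)\in M$, $\sigma>0$ and $\rho=|x-\xi(2\sigma,y)|$, with $|y|$ and $\rho$ sufficiently small. Suppose that $\rho\ge K_0\sigma$ and $s\le\sigma$ on $(y-K_0\rho,y+K_0\rho)$. Then $(x,y)$ is a regular point of multiplicity one and lies in the image of $X_W$.*

*Proof.* Otherwise take counterexamples with $\delta\to0$, $K_0\to\infty$ and $(|y|+\rho)/r_0\to0$. Blow up about $(\xi(2\sigma,y),y)$ at scale $\rho$. By (2.3) the limit contains $\mathbf C$, and by the density bound it equals $\mathbf C$. By Allard's theorem, $M$ is then a single multiplicity-one graph near the given point, and this graph must be the image of $X_W$. ∎

## 3. A Green's operator for complex $y$

Define a norm on $\mathbb C$ and its balls by
$$|z|_*=|z|+\vartheta|\operatorname{Im}z|,\qquad \Omega_t=\{|z|_*<t\},\qquad \hat\Omega_t=\Omega_t\cup\mathbb R.$$
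We write $z$ for the complexified variable $y$.

A segment is *admissible* if its slope is at most $1/\vartheta$ in absolute value. A *contour* is a piecewise linear graph over $\mathbb R$, contained in $\hat\Omega_t$, with at most five pieces, all admissible. Every point of the convex set $\Omega_t$ is joined to $\pm t$ by admissible segments. Hence every admissible segment in $\hat\Omega_t$ lies on a contour.

Functions of $(x,z)$ will always be holomorphic in $z\in\Omega_t$ and real for real $z$. They may be discontinuous at $\pm t$. Put
$$|f|_{j,R}=\|f(R\,\cdot)\|_{H^j(C\cap\{1<r<2\})},\qquad \|f\|_{j,R}=\sup_I\Big(\frac1R\int_I|f(z)|_{j,R}^2|dz|\Big)^{1/2},$$
where $I$ ranges over admissible segments of length at most $R$ in the domain of $f$. Define
$$N_R(V)=\sup_z|DV(z)|_{k,R}+\|DV\|_{k+1,R}+R\|\partial_zDV\|_{k,R},$$
$$N_R^+(V)=N_R(V)+R^{-1}\sup_z|V(z)|_{k,R},\qquad \|f\|_Y=\sup_{R>0}R^{2+\beta}\|f\|_{k,R}.$$
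If the disc of radius $\rho$ about $z$ lies in $\Omega_t$, the mean value inequality gives
$$|f(z)|_{j,R}\lesssim\max(1,R/\rho)^{1/2}\|f\|_{j,R}.\tag{3.1}$$

**Proposition 5.** *There is a linear operator $G$ on functions on $C\times\hat\Omega_t$ such that $LGf=f$ and*
$$N_R^+(Gf)\lesssim R^{-1-\beta}\|f\|_Y,$$
*uniformly in $t\ge0$. For real $y$, $Gf$ is the unique $O(r^{-\beta})$ solution on $\mathbf C$. In particular, $Gf|_{\mathbb R}$ depends only on $f|_{\mathbb R}$.*

*Proof.* Let $\mathcal B$ be the square root of the Friedrichs extension of $-L_C$. For $z$ on a contour $\Gamma$, oriented from left to right, set
$$Gf(z)=-\frac12\int_\Gamma\mathcal B^{-1}e^{\mp(z-w)\mathcal B}f(w)\,dw,\tag{3.2}$$
with the sign that makes the exponential decay. We interpret this as the sum of the terms $G\mathcal P_\Lambda1_Sf$ over dyadic $\Lambda$ and $S$. Here $\mathcal P_\Lambda=1_{[\Lambda,2\Lambda)}(\mathcal B)$, and $1_S$ is the indicator of $\{S<r<2S\}$.

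By Cauchy's theorem, each term is independent of $\Gamma$ and holomorphic in $\Omega_t$. The corners cause no difficulty, since (3.1) gives $f(w)=O(|w\mp t|^{-1/2})$ in nontangential sectors. Differentiating twice shows that $L$ applied to each term gives $\mathcal P_\Lambda1_Sf$.

*Convergence.* On each eigenspace of $\Delta_\Sigma$, after multiplication by $r^{m/2}$, the operator $\mathcal B$ is diagonalized by a Hankel transform. Its kernel is $\sqrt{r\rho}\,\mathsf J_\varkappa(r\rho)$, with $\varkappa\ge\beta-\gamma\ge\frac12$. The bound $|\mathsf J_\varkappa(X)|\le(X/2)^\varkappa/\Gamma(\varkappa+1)$ and a Hilbert–Schmidt estimate in each mode give
$$\|1_R\mathcal P_\Lambda\|_{L^2\to L^2}\lesssim\phi(R\Lambda),\qquad \phi(X)=\min(1,X)^{5/4}.$$
On a contour, $|\operatorname{Re}(z-w)|\gtrsim|z-w|$. Also $\|1_Sf\|_{L^2(C)}=S^{1+\beta}|f|_{0,S}$. By Cauchy–Schwarz,
$$\int_\Gamma e^{-\Lambda|\operatorname{Re}(z-w)|}\|1_Sf(w)\|_{L^2}|dw|\lesssim\frac{\max(1,S\Lambda)^{1/2}}{S\Lambda}\|f\|_Y.$$
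Therefore
$$\|1_RG\mathcal P_\Lambda1_Sf(z)\|_{L^2}\lesssim R\cdot\frac{\phi(R\Lambda)}{R\Lambda}\cdot\frac{\phi(S\Lambda)\max(1,S\Lambda)^{1/2}}{S\Lambda}\,\|f\|_Y.$$
Summing over $S$ and then over $\Lambda$ gives $\sup_z|Gf(z)|_{0,R}\lesssim R^{-\beta}\|f\|_Y$.

*Regularity.* Scale to $R=1$ and put $V=Gf$. Write $L^2_{ul}$ for uniformly local $L^2$ along $\Gamma$. Suppose that $V$ is bounded in $L^2_{ul}H^j$ on an annulus, where $0\le j\le k+1$. For a cutoff $\zeta(r)$ in that annulus, $v=\zeta V$ satisfies
$$v_{zz}-\tilde{\mathcal B}^2v=\zeta f+[L_C,\zeta]V-v\in L^2_{ul}H^{j-1},\qquad\tilde{\mathcal B}=(1+\mathcal B^2)^{1/2}.$$
The homogeneous equation has no nonzero bounded solution, so $v$ is given by (3.2) with $\tilde{\mathcal B}$ in place of $\mathcal B$.

The kernel $\tilde{\mathcal B}e^{\mp(z-w)\tilde{\mathcal B}}$ acts boundedly on $L^2(\Gamma;L^2(C))$, by the spectral theorem and Schur's test. It decays exponentially for $|z-w|\ge1$, so it also acts boundedly on $L^2_{ul}$. On functions supported in a fixed annulus, the norms defined by powers of $\tilde{\mathcal B}$ are equivalent to Sobolev norms. Hence $v,v_z,v_{zz}$ are bounded in $L^2_{ul}H^{j+1}$, $L^2_{ul}H^j$ and $L^2_{ul}H^{j-1}$ respectively. Induction on $j$, followed by the Sobolev inequality along $\Gamma$, proves the estimate.

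*Uniqueness.* Suppose that $LV=0$ on $\mathbf C$, $V=O(r^{-\beta})$ and $\sup r^\beta V>0$. After dilating, translating and passing to a limit, we may assume that the supremum is attained. This contradicts $Lr^{-\beta}=(m-\beta^2)r^{-\beta-2}<0$. The same applies to $-V$. ∎

## 4. Holomorphic models of $M$

From now on $0<\sigma\le t\ll r_0$. Put
$$\varphi_\sigma(R)=\max(1,\sigma/R)^{1+\beta},\qquad\psi=1-\chi_{r_0/2}.$$
A function $U$ on $(C\cap\{r<2r_0\})\times\Omega_t$ is *$\sigma$-small* if
$$N_R(U)\le\delta\varphi_\sigma(R)\quad(R\le r_0),\qquad|\xi_U(r_0,0)|\le r_0.$$
In that case $|\mathbf x|\lesssim r_0\le\delta^2$ for $r\ge\sigma/2$. Since $H^k$ is an algebra, (2.2) gives, for $\sigma$-small $U,U'$ and $R\ge\sigma/2$,
$$R\|Q(U)\|_{k,R}\lesssim\delta^2,\qquad R\|Q(U)-Q(U')\|_{k,R}\lesssim\delta N_R^+(U-U').\tag{4.1}$$
The same holds over $(-t,t)$ with $\hat W$ in place of $U'$.

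**Definition.** Suppose that $K_1s\le\sigma$ on $(-t,t)$. A *model of size $(t,\sigma)$* is a $\sigma$-small function $U$ such that, for real $|y|<t$,
$$U=\hat W+Gf_U,\qquad\text{where } f_U=1_{(-t,t)}\,\psi\,\big(\chi_\sigma Q(U)-L\hat W\big).$$

By the identity theorem, a model satisfies $LU=\chi_\sigma Q(U)$ for $r<r_0/2$ and all $z\in\Omega_t$.

**Lemma 6 (comparison).** *Let $U$ be a model of size $(t,\sigma)$. Then $\|f_U\|_Y\lesssim\delta^2\sigma^{1+\beta}$, and*
$$N_R^+(U-\hat W)\lesssim\delta^2(\sigma/R)^{1+\beta}\quad\text{over }(-t,t).$$
*If $U'$ is a model of size $(t',\sigma')$ with $t'\le t$ and $\sigma'\le\sigma$, then $U-U'$ satisfies the same bound over $\Omega_{t'}$.*

*Proof.* On $(-t,t)$ we have $L\hat W=Q(\hat W)$ for $r>\sigma$. So there
$$f_U=\psi\chi_\sigma\big(Q(U)-Q(\hat W)\big)-(1-\chi_\sigma)L\hat W.$$
This has finite norm. By (4.1) and Proposition 5, $\|f_U\|_Y\lesssim\delta\|f_U\|_Y+\delta^2\sigma^{1+\beta}$. The first two claims follow.

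The function $h=f_{U'}-f_U$ equals $-f_U$ outside $(-t',t')$. It extends holomorphically to $\Omega_{t'}$ as
$$\psi\chi_\sigma\big(Q(U')-Q(U)\big)+(\chi_{\sigma'}-\chi_\sigma)Q(U').$$
By the identity theorem, $U'-U=Gh$ on $\Omega_{t'}$. As before, $\|h\|_Y\lesssim\delta\|h\|_Y+\delta^2\sigma^{1+\beta}$. ∎

We construct models by the following contraction argument. Suppose that $U^0$ satisfies the $\sigma$-smallness conditions with both bounds halved, and that $\|h\|_Y\le c\delta\sigma^{1+\beta}$ for a small constant $c$. By (4.1) and Proposition 5, the equation
$$f=1_{\Omega_t}\psi\chi_\sigma\big(Q(U^0+Gf)-Q(U^0)\big)+h\tag{4.2}$$
has a solution with $\|f\|_Y\le2\|h\|_Y$, and $U^0+Gf$ is $\sigma$-small.

**Lemma 7 (continuation).** *Let $U$ be a model of size $(t,\sigma)$, and let $\sigma\le t'\le t$. Suppose that $N_R(U)\le\delta^{3/2}\varphi_\sigma(R)$ over $\Omega_{t'}$ for all $R\le r_0$, and that $K_1s\le\sigma/2$ on $(-t',t')$. Then there is a model of size $(t',\sigma/2)$.*

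*Proof.* Lemma 6 gives $|\xi_U(r_0,0)|\lesssim\delta^2r_0$. Solve (4.2) with parameters $(t',\sigma/2)$, with $U^0=U$, and with
$$h=1_{\Omega_{t'}}(\chi_{\sigma/2}-\chi_\sigma)Q(U)-1_{\mathbb R\setminus(-t',t')}f_U.$$
This is possible because $\|h\|_Y\lesssim\delta^2\sigma^{1+\beta}$. Then $U'=U+Gf$ satisfies $f_{U'}=f_U+f$ on $\mathbb R$, so it is a model. ∎

**Lemma 8 (initial models).** *Fix $\epsilon>0$. For all small $t$ and all $\sigma\in[\epsilon t,t]$ there is a model $U$ of size $(t,\sigma)$ with $N_R(U)\le\delta^2\varphi_\sigma(R)$ for all $R\le r_0$. Moreover $\sup_{\sigma\le R\le t}N_R^+(U)\to0$ as $t\to0$, uniformly in $\sigma$.*

*Proof.* For a fixed large $K\ge2$, the function $U^0=\chi_{Kt}W$ is holomorphic on $\Omega_t$ and has $N_R(U^0)\lesssim\delta^3$. Let $\zeta$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$V^0=\zeta(y/t)(1-\chi_{Kt})\hat W,\qquad h=1_{\Omega_t}\psi\big(\chi_\sigma Q(U^0)-LU^0\big)+1_{\mathbb R\setminus(-t,t)}LV^0.$$
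Then $h$ is supported in $r\le2Kt$. The quantities $R\|h\|_{k,R}$ are bounded. By the decay of $W/r$, they tend to zero as $t\to0$ on $R\ge\epsilon't$, for each $\epsilon'>0$. Hence $\|h\|_Y=o(t^{1+\beta})$.

Solve (4.2) and put $U=U^0+Gf$. On $\mathbb R$ we have $f_U=f-LV^0$, and $GLV^0=V^0$ by uniqueness. Since $\hat W-V^0=U^0$ on $(-t,t)$, the function $U$ is a model. The bounds follow from Proposition 5, because $U^0=0$ for $r\le2t$. ∎

## 5. The neck function

### The frozen equation

For functions on $C$, regarded as independent of $y$, write
$$[w]_R=|Dw|_{k+1,R},\qquad\langle f\rangle_R=R|f|_{k,R}.$$
Let $P=(\xi_0,y_0,v)\in\mathbb C^n\times\mathbb C\times\mathbb C^n$ be small. Define $Q_P(w)$ by evaluating (2.2) on $w+y\,v\cdot\nu$, with $\mathbf x$ replaced by $(\xi_0,y_0,0)$.

For real $P$, the quantity $L_Cw-Q_P(w)$ is the mean curvature, in the constant metric $g(\xi_0,y_0)$, of the cylinder over $X_w$ with direction $(v,1)$. Equivalently, it is the mean curvature of $X_w$ for the quotient inner product on $\mathbb R^n\cong\mathbb R^{n+1}/\mathbb R(v,1)$. Let $S_P$ be the inverse square root of the matrix of this inner product.

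Let $a$ be a small element of the orthogonal complement of $\mathfrak{so}(p+1)\oplus\mathfrak{so}(q+1)$ in $\mathfrak{so}(n)$, and put $b=(P,a)$. As in Lemma 3, write the hypersurface $S_Pe^a\{x+\lambda r^{-\gamma}\nu\}$ locally as $X_w$, with
$$w=E_b+\lambda J_b+O(\lambda^2).$$
The functions $E_b$ and $J_b$ are homogeneous of degrees $1$ and $-\gamma$, and are analytic in $b$. We have $E_0=0$ and $J_0=r^{-\gamma}$. The hypersurface has mean curvature $O(\lambda^2)$, so
$$L_CE_b=Q_P(E_b),\qquad L_CJ_b=dQ_P(E_b)J_b.$$
These functions and identities extend holomorphically to small complex $b$.

Put $\Pi=\Pi_0+\Pi_2$. The map $(a,F)\mapsto\Pi(E_b+FJ_b)|_{r=1}$ has invertible derivative at the origin. Thus, whenever $b$, $b'$, $FR^{-1-\gamma}$ and $F'R^{-1-\gamma}$ are small,
$$|a-a'|+\frac{|F-F'|}{R^{1+\gamma}}\lesssim|P-P'|+\frac1R\Big|\Pi(E_b+FJ_b-E_{b'}-F'J_{b'})|_{r=R}\Big|.\tag{5.1}$$

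We use two standard consequences of separation of variables on $C$ (compare [CHS]). Call $\lambda$ *nonexceptional* if it is not the degree of a homogeneous Jacobi field.

- If $\lambda$ is nonexceptional and $|f|_{k,R}\le R^{\lambda-2}$ for all $R$, then $L_Cw=f$ has a solution with $|w|_{k+2,R}\le K(\lambda)R^\lambda$.
- A Jacobi field that is $O(r^{\lambda_1}+r^{\lambda_2})$ is a sum of homogeneous ones with degrees in $[\lambda_1,\lambda_2]$.

**Lemma 9.** *Fix nonexceptional $\lambda_1<\lambda_2\le1+\mu$ with $-\gamma'<\lambda_1<0$. Let $w$ be defined on $R_1<r<2R_2$, let $R_*>0$ satisfy $2R_1\le R_*\le R_2$, and put*
$$\omega(R)=(R/R_*)^{\lambda_1-1}+(R/R_*)^{\lambda_2-1}.$$
*At $r=R_*$, assume that $\Pi_0w=0$ if $-\gamma\in(\lambda_1,\lambda_2)$, and that $\Pi_2w=0$ if $1\in(\lambda_1,\lambda_2)$. Then, provided the left side is finite,*
$$\sup_{R_1\le R\le R_2}\frac{[w]_R}{\omega(R)}\lesssim\sup_{R_1\le R\le R_2}\frac{\langle L_Cw\rangle_R}{\omega(R)}+\frac{[w]_{R_1}}{\omega(R_1)}+\frac{[w]_{R_2}}{\omega(R_2)}.$$
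*If $R_1=0$, the term at $R_1$ is omitted.*

*Proof.* Subtract a translation field and cut $w$ off on $R_2<r<2R_2$. If $R_1>0$, also interpolate to a translation field on $R_1<r<2R_1$. By the Poincaré inequality, the errors this produces in $L_Cw$ are bounded by the last two terms. Now $w$ is defined on all of $C$ and is $O(r^{\lambda_1})$.

Split $L_Cw$ by a cutoff at $R_*$. Solve for the inner part with exponent $\lambda_1$ and for the outer part with exponent $\lambda_2$. These two solutions obey the required bound. The remainder is a sum of homogeneous Jacobi fields with degrees in $(\lambda_1,\lambda_2)$. Translations do not contribute to $[\,\cdot\,]_R$, and the other coefficients are bounded using the conditions at $R_*$. ∎

### Expansion of a model

For a model of size $(t,\sigma)$, put $\ell=\sqrt{\sigma t}$.

**Proposition 10.** *Let $U$ be a model with $\sigma/t$ sufficiently small. There are holomorphic functions $b=(P,a)$ and $F$ on $\Omega_{t-\ell}$, real on the real axis, with $|b|\lesssim\delta$, $|F|\lesssim\sigma^{1+\gamma}$ and*
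$$[U(z)-E_{b(z)}-F(z)J_{b(z)}]_R\lesssim\omega(R):=(\sigma/R)^{\gamma+3/2}+(R/\ell)^\mu\tag{5.2}$$
*for $2\sigma\le R\le\ell$. Here $P(z)=\big(\xi_U(2\sigma,z),\,z,\,\partial_z\xi_U(2\sigma,z)\big)$.*

*Proof.* Fix $z\in\Omega_{t-\ell}$. The disc of radius $\ell/2$ about $z$ lies in $\Omega_t$. By (3.1) and Cauchy's estimate, within distance $\ell/4$ of $z$ and for $R\le\ell$,
$$|DU|_{k+1,R}\lesssim\delta\varphi_\sigma(R),\qquad|\partial_zDU|_{k+1,R}\lesssim\varphi_\sigma(R)/\ell.\tag{5.3}$$
Both $u/r$ and $\xi_r$ are components of $DU$. Integrating $\partial_z\xi_r$ from $2\sigma$, we get, at $z$,
$$|u_z|_{k+1,R}+|\xi_z-v|_{k+1,R}\lesssim(R/\ell)\varphi_\sigma(R),\tag{5.4}$$
where $v$ is the last component of $P(z)$. Also $\mathbf x$ differs from its frozen value by $O(R)$ for $R\ge\sigma/2$. So $w=U(z)$ satisfies
$$L_Cw=\chi_\sigma Q_P(w)+e,\qquad\langle e\rangle_R\lesssim(R/\ell)\varphi_\sigma(R)\quad(R\le\ell).\tag{5.5}$$

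*First approximation.* Let $\omega_1=(\sigma/R)^2+(R/\ell)^\mu$. Choose $a_1=O(\delta)$ so that $\Pi_2(w-E_{P,a_1})=0$ at the radius where the two terms of $\omega_1$ agree. For $R\ge2\sigma$,
$$\langle L_C(w-E_{P,a_1})\rangle_R\lesssim\delta[w-E_{P,a_1}]_R+R/\ell.$$
Apply Lemma 9 with exponents $(-1,1+\mu)$, $R_1=2\sigma$ and $R_2=\ell$, and absorb the term containing $\delta$. This gives $[w-E_{P,a_1}]_R\lesssim\omega_1(R)$.

*Second approximation.* Let $R_*$ be the radius where the two terms of $\omega$ agree. Define $(a,F)$ by
$$\Pi(w-E_b-FJ_b)|_{r=R_*}=0.$$
By the inverse function theorem, $(a,F)$ is holomorphic in $z$ and real for real $z$, and $|a|\lesssim\delta$. By (5.1), $|a-a_1|\lesssim\omega_1(R_*)$. Since $\omega_1^2\lesssim\omega$ and $\omega(R_*)\le2\omega(R)$, we get $[w-E_b]_R^2\lesssim\omega(R)$.

Put $w'=w-E_b-FJ_b$ and $\Phi=|F|\sigma^{-1-\gamma}$. Taylor expansion of $Q_P$ at $E_b$ gives
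$$\langle L_Cw'\rangle_R\lesssim\delta[w']_R+[w-E_b]_R^2+R/\ell\lesssim\delta[w']_R+\omega(R).$$
Lemma 9 with exponents $(-\gamma-\frac12,1+\mu)$ yields $[w']_R\lesssim(1+\Phi)\omega(R)$.

Finally, evaluate $FJ_b=w-E_b-w'$ at a radius $K\sigma\le R_*$. This gives
$$\Phi\lesssim K^{1+\gamma}+(1+\Phi)K^{-1/2}.$$
For a large fixed $K$ we conclude that $\Phi\lesssim1$, which proves (5.2). ∎

**Lemma 11.** *The following hold for all small $\epsilon>0$.*

**(a)** *Let $U,U'$ be models of sizes $(t,\sigma)$ and $(t',\sigma/2)$, with $\sigma/\epsilon\le t'\le t$. Then, where both expansions are defined,*
$$|b-b'|+\sigma^{-1-\gamma}|F-F'|\lesssim\epsilon^{c_0}.$$

**(b)** *There is $\bar\sigma(\epsilon)>0$, nondecreasing in $\epsilon$, such that every model with $\sigma/t\le\epsilon$ and $\sigma\le\bar\sigma(\epsilon)$ satisfies*
$$|b|+\sigma^{-1-\gamma}|F|\lesssim\epsilon^{c_0}\quad\text{on }\Omega_{t-\ell}\cap\Omega_{2\sigma/\epsilon}.$$

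*Proof.* Put $K=\epsilon^{-2c_0}$ and $R=K\sigma$. By the choice of $c_0$, we have $(K\epsilon^{1/2})^\mu=K^{-\gamma-3/2}$. So at radius $R$ the errors in (5.2), (5.4) and Lemma 6 are all $\lesssim K^{-\gamma-3/2}$.

In case (a), Lemma 6 and (5.4) give $|P-P'|\lesssim K^{-\gamma-3/2}$. Then (5.1) gives
$$|a-a'|+|F-F'|(K\sigma)^{-1-\gamma}\lesssim K^{-\gamma-3/2}.$$
This proves (a), since $K^{-1/2}=\epsilon^{c_0}$.

For (b), compare $U$ with the model of size $(\min(t,2\sigma/\epsilon),\sigma)$ from Lemma 8. Over the smaller domain, $N_R^+(U)\lesssim K^{-\gamma-3/2}+o(1)$ as $\sigma\to0$. The $o(1)$ is uniform for $\epsilon$ bounded away from zero. By (5.4), the same bound holds for $|P|$. Now apply (5.1) with $b'=0$ and $F'=0$. ∎

### The geometric meaning of $F$

**Lemma 12.** *Let $U_i$ be models with $t_i\to0$ and $\sigma_i/t_i\to0$. Let $y_i$ be real with $|y_i|<t_i-\ell_i$, and suppose that*
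$$b_i(y_i)\to0,\qquad\sigma_i^{-1-\gamma}F_i(y_i)\to\lambda.$$
*Then a subsequence of $\sigma_i^{-1}\big(M-(\xi_W(2\sigma_i,y_i),y_i)\big)$ converges to a translate of $H(\lambda)\times\mathbb R$, with multiplicity one. If $\lambda=0$, then $s(y_i)/\sigma_i\to0$.*

*Proof.* Pass to a blow-up $M_\infty$ and to a limit $W_\infty$ of the rescaled parametrizations on $r>1$. By (5.2)–(5.4) and Lemma 6,
$$DW_\infty=D(\lambda r^{-\gamma})+O(r^{-\gamma-3/2})\qquad(r\ge2),$$
uniformly in $y\in\mathbb R$. The bound on $\partial_r\xi_\infty$ shows that $\xi_\infty$ has a limit as $r\to\infty$. The bound on $\partial_y\xi_\infty$ shows that this limit is independent of $y$. So, after a bounded translation,
$$W_\infty=\lambda r^{-\gamma}+O(r^{-\gamma-1/2}).$$
By Lemma 4, the image of $X_{W_\infty}$ is all of $M_\infty$ for large $r$.

Define $T(x)$ by $x\in H(T(x))$. On $M_\infty$ we then have $T\to\lambda$ as $r\to\infty$, uniformly in $y$. Suppose that the supremum or the infimum of $T$ on $M_\infty$ is some $\lambda'\ne\lambda$. Translating in $y$ and passing to a limit, we may assume that it is attained. Then $M_\infty$ touches $H(\lambda')\times\mathbb R$ from one side.

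There is a contact point at which $H(\lambda')\times\mathbb R$ is smooth. This needs proof only for $\lambda'=0$. In that case it follows from Ilmanen's theorem [Il]: two stationary integral $n$-varifolds of codimension one whose supports meet in an $\mathcal H^{n-2}$-null set are disjoint.

By the strong maximum principle of Solomon–White [SW], a stationary varifold that touches a connected smooth minimal hypersurface from one side contains it. So $M_\infty\supset H(\lambda')\times\mathbb R$, which contradicts $T\to\lambda$. Hence $T\equiv\lambda$ on $M_\infty$. The constancy theorem and the density bound give the first claim.

If $\lambda=0$, Lemma 3 provides parametrizations that tend to zero locally on $r>0$. By uniqueness they agree with the rescaled $W$ at large radii, so they continue it analytically. Now apply $(*)$. ∎

**Lemma 13 (improvement).** *There is $\eta>0$ with the following property. Let $U$ be a model with $t\le\eta$ and $\sigma/t\le\eta$. Suppose that $|b|\le\eta$ and $|F|\le\eta\sigma^{1+\gamma}$ on $\Omega_{t'}$, where $t'\le t-\ell$. Then $K_1s\le\sigma/2$ on $(-t',t')$, and*
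$$N_R(U)\le\delta^2\varphi_\sigma(R)\quad\text{over }\Omega_{t'},\text{ for all }R\le2\sigma.$$

*Proof.* The first claim follows from Lemma 12 by contradiction.

For the second, let $w=U(z)$ with $z\in\Omega_{t'}$, and fix a large $K$. By (5.5) and (5.2), for $R\le K\sigma$,
$$\langle L_Cw\rangle_R\lesssim\delta[w]_R+\eta+K\eta^{1/2}\varphi_\sigma(R),\qquad[w]_{K\sigma}\lesssim\eta+K^{-\gamma-3/2}+(K\eta^{1/2})^\mu.$$
Apply Lemma 9 with exponents $(-\beta,-\gamma-\frac14)$, $R_1=0$, $R_*=\sigma$ and $R_2=K\sigma$. No exceptional degree lies between these exponents, and the left side is finite by (5.3). For $R\le2\sigma$ we obtain
$$[w]_R\lesssim\big(K^{-1/4}+o(1)\big)\varphi_\sigma(R)\qquad\text{as }\eta\to0.$$
By (5.3), (5.4) and $|v|\le\eta$, the remaining terms of $N_R(U)$ are $\lesssim\eta^{1/2}\varphi_\sigma(R)$. Choose $K$ large and then $\eta$ small. ∎

## 6. The iteration, and alternative (A)

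Choose $\epsilon_*$ with $\epsilon_*^{c_0}\ll\eta$, and then a small $t_0\le\min(\eta,\bar\sigma(\epsilon_*))$. Put $\sigma_j=2^{-j}\epsilon_*t_0$. Let $U_0$ be the model of size $(t_0,\sigma_0)$ from Lemma 8.

Suppose that models $U_i$ of size $(t_i,\sigma_i)$ have been constructed for $i\le j$, with $\epsilon_i:=\sigma_i/t_i\le\epsilon_*$. Define
$$t_{j+1}=\max\{t\le t_j-\ell_j:\ |F_j|\le\eta\sigma_j^{1+\gamma}\text{ on }\Omega_t\}.\tag{6.1}$$
We claim that whenever $\epsilon_j\le\epsilon\le\epsilon_*$ and $t_j\le\bar\sigma(\epsilon)$,
$$\epsilon_{j+1}\le\tfrac23\epsilon,\qquad\sup|b_j|+\sigma_j^{-1-\gamma}|F_j(0)|\lesssim\epsilon^{c_0}.\tag{6.2}$$

Lemma 11(b) bounds $F_j(0)$. It also gives $t_{j+1}\ge\min(t_j-\ell_j,2\sigma_j/\epsilon)$, which implies the first inequality.

To bound $b_j$, let $i\le j$ be the least index with $\sigma_i\le\epsilon t_j$. Then $t_j\le2\sigma_i/\epsilon$, so Lemma 11(b) gives $|b_i|\lesssim\epsilon^{c_0}$ on $\Omega_{t_j-\ell_j}$. By Lemma 11(a),
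$$|b_j-b_i|\lesssim\sum_{l=i}^{j-1}(\sigma_l/t_j)^{c_0}\lesssim\epsilon^{c_0}.$$
This proves (6.2).

Taking $\epsilon=\epsilon_*$, we see that Lemma 13 applies to $U_j$ with $t'=t_{j+1}$, as it did to each earlier model. We now estimate $N_R(U_j)$ over $\Omega_{t_{j+1}}$.

- For $R\le2\sigma_j$, use Lemma 13.
- For $\sigma_i\le R\le2\sigma_i$ with $i<j$, compare with $U_i$ by Lemma 6, and use Lemma 13 for $U_i$.
- For $R\ge\sigma_0$, compare with $U_0$, and use Lemma 8.

In all cases $N_R(U_j)\lesssim\delta^2\varphi_{\sigma_j}(R)$, with a constant independent of $j$. Lemma 7 now provides $U_{j+1}$, so the construction continues indefinitely.

**The case $t_j\to t_\infty>0$.** Here $s=0$ on $(-t_\infty,t_\infty)$. By Lemma 11(a), $b_j$ converges uniformly on $\Omega_{t_\infty}$ to a holomorphic function $b=(\xi_*,z,v,a)$. By Lemma 6,
$$\xi_*(y)=\lim_{r\to0}\xi_W(r,y)\qquad\text{for real }y.$$
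Apply Lemma 4 with $\sigma\to0$. It shows that every point of $M$ near $0$ and off the analytic arc $\{(\xi_*(y),y)\}$ is regular, has multiplicity one, and lies in the image of $X_W$.

For small $R$, choose $j$ with $R$ comparable to $\sigma_j^{3/4}$, so that $\sigma_j\ll R\ll\ell_j$. By (5.2), (5.4) and Lemma 6, the rescalings of $X_W$ at $(\xi_*(y),y)$ converge as $R\to0$ to the cylinder over $S_Pe^aC$ with direction $(v,1)$. This cylinder is isometric to $\mathbf C$ for the metric $g(\xi_*(y),y)$. In particular every point of the arc is singular. This is alternative (A).

## 7. Alternative (B)

Assume now that $t_j\to0$. By (6.2), $\epsilon_j\to0$ and $\sup|b_j|\to0$. In this section, constants in $O(\cdot)$ may depend on all the fixed parameters.

Put $\Omega=\Omega_1$, $\rho_j=t_{j+1}/t_j$ and
$$h_j(z)=\frac{F_j(t_{j+1}z)}{\eta\,\sigma_j^{1+\gamma}}.$$
By (6.1), (6.2) and Lemma 11(a),
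$$|h_j|\le1,\qquad h_j(0)\to0,\qquad\sup_\Omega|h_{j+1}(z)-\kappa h_j(\rho_{j+1}z)|=O(\epsilon_{j+1}^{c_0}).\tag{7.1}$$
We always have $\rho_j\le1-\sqrt{\epsilon_j}$. Call $j$ *free* if this inequality is strict. For free $j$, (6.1) gives $\sup_\Omega|h_j|=1$.

We need a three-circles theorem for $\Omega$ that remains accurate on thin annuli.

**Lemma 14.** *Let $h$ be holomorphic on $\Omega$, with $|h|\le1$ on $\Omega$ and $|h|\le e^{-A}$ on $e^{-\Lambda}\Omega$, where $A,\Lambda>0$. Then for $0\le\tau\le\Lambda$,*
$$\log|h|\le-A\Big(\frac\tau\Lambda-3\vartheta\min(1,\Lambda^{-1})\Big)\quad\text{on }e^{-\tau}\Omega.$$

*Proof.* It suffices to treat $0<\tau<\Lambda$ and a point $z_1$ with $|z_1|_*=e^{-\tau}$. Write $z=z_1e^{X+iY}$. Then
$$\log|z|_*=X-\tau+\phi(Y),\qquad|\phi(Y)|\le\vartheta\min(1,|Y|).$$
Consider the strip $-\Lambda<\log|z|_*<0$. The subharmonic function $A^{-1}\log|h|$ is nonpositive there, and is at most $\Lambda^{-1}\log|z|_*$ on the boundary.

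In the strip $|X|\le\Lambda+|Y|/2$, so $3+(Y^2-X^2)/\Lambda^2\ge|Y|/\Lambda$. Hence both
$$\frac{X-\tau+\vartheta}\Lambda\qquad\text{and}\qquad\frac{X-\tau}\Lambda+\vartheta\Big(3+\frac{Y^2-X^2}{\Lambda^2}\Big)$$
are harmonic majorants. The maximum principle applies because the first is periodic in $Y$ and the second tends to $+\infty$. Evaluate them at $X=Y=0$. ∎

**Proposition 15.** *There are an integer $d\ge1$ and a sign such that $h_j\to\pm z^d$ uniformly on $\Omega$, and $\rho_j\to\kappa^{-1/d}$.*

*Proof.* **Step 1: $\rho_j$ does not tend to $1$.** Suppose that it does, and put $\tau_j=-\log t_{j+1}$. Then $\tau_j\to\infty$ and $\tau_j=o(j)$. So $\epsilon_j\le2^{-j/2}$ for large $j$, and $\tau_j-\tau_{j-1}=O(2^{-j/4})$ whenever $j$ is not free.

Iterating (7.1) gives, for $l\ge j$,
$$\sup_\Omega|h_l(z)-\kappa^{l-j}h_j(e^{\tau_j-\tau_l}z)|=O(\kappa^{l-j}2^{-c_0j/2}).$$
Put $j_i=\lfloor\alpha^i\rfloor$ and $\Lambda_i=\tau_{j_{i+1}}-\tau_{j_i}$. By (2.1), for large $i$ this error is at most $\frac12$ when $j=j_i$ and $l\le j_{i+2}$.

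Take $j=j_i$ and $\Lambda=\Lambda_i+\Lambda_{i+1}$. Then $|h_j|\le\frac32\kappa^{j-j_{i+2}}$ on $e^{-\Lambda}\Omega$. If $l$ is the last free index in $(j_i,j_{i+1}]$, then
$$\sup_{e^{\tau_j-\tau_l}\Omega}|h_j|\ge\tfrac12\kappa^{j-j_{i+1}},\qquad\tau_l-\tau_j=\Lambda_i-O(2^{-j/4}).$$
Since $(j_{i+1}-j_i)/(j_{i+2}-j_i)=\frac1{1+\alpha}+O(\alpha^{-i})$, Lemma 14 gives
$$\Lambda_i\le\Big(\frac1{1+\alpha}+O(\alpha^{-i})\Big)\Lambda+3\vartheta\min(\Lambda,1)+O(\alpha^{-i}).\tag{7.2}$$
This also holds if there is no free index, since then $\Lambda_i=O(2^{-j/4})$.

First use $\min(\Lambda,1)\le\Lambda$. By (2.1), there is $\alpha'>1$ such that
$$\Lambda_{i+1}\ge\alpha'\Lambda_i-O(\alpha^{-i})$$
for large $i$. Because $\sum\Lambda_i=\infty$, the sequence $\alpha^i\Lambda_i$ is unbounded. So from some index on, $\Lambda_i$ grows at least geometrically.

Now use $\min(\Lambda,1)\le1$ in (7.2). This gives
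$$\Lambda_{i+1}\ge\alpha\big(1-O(\alpha^{-i}+\Lambda_i^{-1})\big)\Lambda_i.$$
The errors are summable, so $\liminf\alpha^{-i}\Lambda_i>0$. This contradicts $\tau_j=o(j)$.

**Step 2: a monomial is a subsequential limit.** By Step 1, there is a subsequence along which $\lim\rho_{j+1}<1$. The indices $j+1$ are then eventually free. By (7.1), $h_j$ therefore has a nonzero locally uniform subsequential limit.

Let $h$ be any nonzero subsequential limit of $(h_j)$. It satisfies $h(0)=0$. Refine the subsequence so that all the limits $\pi_i=\lim\rho_{j+1}\cdots\rho_{j+i}$ exist, and put $\pi_0=1$. Then
$$h_{j+i}\to h^i:=\kappa^ih(\pi_i\,\cdot)$$
locally uniformly, and uniformly on $\Omega$ if $\pi_i<1$.

If $\pi_i<\pi_{i-1}$, then $j+i$ is eventually free, so $\sup_\Omega|h^i|=1$. In particular no $\pi_i$ is zero. Since $|h^i|\le1$, we have $\pi_i\to0$. Along the infinitely many $i$ with $\pi_i<\pi_{i-1}$, the functions $h^i$ therefore converge uniformly to $\pm z^{\operatorname{ord}_0h}$.

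Let $d\ge1$ be the least vanishing order of any nonzero subsequential limit, and put
$$e_j=\min_\pm\sup_\Omega|h_j\mp z^d|.$$
We have shown that $\liminf e_j=0$.

**Step 3: the monomial is attracting.** Let $\theta>0$ be small depending on $d$. Take any subsequence with $e_j\le\theta$, and refine it as in Step 2. By minimality of $d$, the limit has the form $h=z^d\tilde h$. By the maximum principle, $|\tilde h\mp1|\le2^d\theta$.

Since $\kappa\sup|h|>1$, we have $\pi_1<1$. Inductively, $\pi_i<\pi_{i-1}$ and $\sup|h^i|=1$ for all $i\ge1$. Thus $\kappa^i\pi_i^d=1+O(\theta)$. The Schwarz lemma gives $\tilde h(\pi_iz)-\tilde h(0)=O(\theta\pi_i)$. Together with $\sup|h^i|=1$, this yields
$$\lim e_{j+i}\le K_d\,\theta\,\kappa^{-i/d},$$
with $K_d$ independent of $i$ and $\theta$.

Choose $I$ with $K_d\kappa^{-I/d}<1$. For each small $\theta$ and all sufficiently large $j$, it follows that $e_j\le\theta$ implies $e_{j+I}\le\theta$, and $e_{j+i}\le K_d\theta$ for $1\le i\le I$. Since $\liminf e_j=0$, we get $e_j\to0$. Finally, (7.1) shows that the sign is eventually constant and that $\kappa\rho_j^d\to1$. ∎

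### Completion of the proof of Theorem 1

We have $\epsilon_{j+1}/\epsilon_j=1/(2\rho_j)\to2^{(1+\gamma)/d-1}$. Since $\epsilon_j\to0$, this forces $d\ge1+\gamma$.

Put $\hat c_j=\pm\eta\sigma_j^{1+\gamma}t_{j+1}^{-d}$. By Proposition 15, $\hat c_{j+1}/\hat c_j\to1$ and
$$F_j(y)=(1+o(1))\,\hat c_jy^d\qquad\text{for }t_{j+2}\le|y|<t_{j+1}.\tag{7.3}$$
On this range $\sigma_j^{-1-\gamma}|F_j(y)|$ is bounded above and away from zero. Define $c(t)=\hat c_j$ for $t_{j+2}\le t<t_{j+1}$. Lemma 12 and Allard's theorem give the convergence stated in (B), with centers
$$x(y)=\xi_W(2\sigma_j,y)+O(\sigma_j)=o(|y|).$$

If $d>1+\gamma$, then $\epsilon_j$ decays geometrically. The $d$-th Taylor coefficient of $F_j$ is $(1+o(1))\hat c_j$. By (7.1) and Cauchy's estimate, consecutive such coefficients have ratio $1+O(\epsilon_{j+1}^{c_0})$. So $\hat c_j$ converges to a nonzero limit, and $c$ can be taken constant.

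If $d=1+\gamma$, then $\gamma=2$, so $m=6$ and $d=3$. In this case $|\hat c_j|$ is comparable to $\epsilon_j^3$, which tends to zero. Also $|c(t)|=t^{o(1)}$, because $\hat c_{j+1}/\hat c_j\to1$.

It remains to show that the singularity is isolated. Suppose that singular points $(x,y)\ne0$ tend to $0$. Since $\rho^{-1}M\to\mathbf C$, Allard's theorem gives $|x|=o(|y|)$. Choose $j$ as in (7.3), and put
$$\rho=|x-\xi_W(2\sigma_j,y)|=o(|y|).$$

If $\rho\le K_0\sigma_j$ along a subsequence, Lemma 12 applies with $\lambda\neq0$. The limit is smooth and has multiplicity one, so $(x,y)$ is eventually regular.

If $\rho>K_0\sigma_j$, we use that $s\le\sigma_j$ on $(-t_j,t_j)$. This interval eventually contains $(y-K_0\rho,y+K_0\rho)$, because $|y|<t_{j+1}$ and $\lim t_{j+1}/t_j<1$. So $(x,y)$ is regular by Lemma 4.

Both cases give a contradiction. Hence (B) holds, and Theorem 1 is proved. ∎
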